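\documentclass[11pt,twoside,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\co{\colon\thinspace}
\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\rH{\mathrm{H}}
\newcommand\HH{\mathrm{HH}}
\newcommand\cD{\mathcal{D}}
\newcommand\cI{\mathcal{I}}
\newcommand\cM{\mathcal{M}}
\newcommand\fE{\mathfrak{E}}
\newcommand\m{\mathfrak{m}}
\newcommand\p{\mathfrak{p}}
\newcommand\ctr{\mathrm{ctr}}
\newcommand\fin{\mathrm{fin}}
\newcommand\ev{\mathrm{ev}}
\newcommand\odd{\mathrm{odd}}
\newcommand\Art{\mathrm{Art}}
\newcommand\Alg{\mathrm{Alg}}
\newcommand\MF{\mathrm{MF}}
\newcommand\map{\mathrm{map}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\Exal{\mathrm{Exal}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\HHom{\underline{\mathrm{Hom}}}
\newcommand\EEnd{\underline{\mathrm{End}}}
\newcommand\RHom{\mathbf{R}\HHom}
\newcommand\DPic{\mathbf{DPic}}
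\DeclareMathOperator\Spec{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}

\begin{document}

\begin{abstract}
We show that proper modules over a $\Z/2$-graded dg algebra of finite type form an algebraic $\infty$-stack, provided families are taken in the contraderived category. This gives a periodic counterpart of To\"en and Vaqui\'e's theorem on moduli of objects, whose literal analogue is false. It follows that the derived Picard group of every smooth and proper $\Z/2$-graded dg category is a group scheme locally of finite type, with tangent space the whole of odd Hochschild cohomology. In characteristic $0$, every odd Hochschild class thus integrates to an algebraic family of autoequivalences.
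\end{abstract}

\title[Contraderived moduli of periodic modules are algebraic]{Contraderived moduli of objects and autoequivalences of periodic dg categories are algebraic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

A differential graded Lie algebra (DGLA) describes a formal neighbourhood of one point, and one would like that neighbourhood to lie in a moduli space. For a $\Z$-graded dg category of finite type, To\"en and Vaqui\'e \cite{TV} constructed such a space, the algebraic stack of proper modules. They deduced that the autoequivalences of a smooth and proper dg category form a group scheme.

Many of the categories for which one wants these statements are only $\Z/2$-graded, including categories of matrix factorisations and Fukaya categories of general closed symplectic manifolds. Their modules are unbounded in both directions, and the obvious moduli functor is not algebraic. Because of Hinich's counterexample \cite[Example 4.3]{Hin}, it fails Schlessinger's conditions even for $\Z/2$-graded vector spaces (Example \ref{hinichex}).

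Pridham \cite{Pri} has repaired the infinitesimal theory of unbounded algebras and modules, by showing that the expected DGLA governs deformations in Positselski's contraderived category. His results concern Artinian and pro-Artinian bases. We show that for periodic modules the same change of viewpoint repairs the global theory. The two notions of family agree over smooth bases, so this has consequences whose statements involve no contraderived categories at all.

Our first main result is Theorem \ref{mainthm}. For a periodic dg algebra $A$ of finite type, it shows that contraderived families of proper $A$-modules form an Artin $\infty$-stack locally of finite type. Modules of bounded dimension form quasi-compact open substacks, and the tangent space at $V$ is $\Ext^{\odd}_A(V,V)$. Periodicity prevents the stack from being $n$-truncated for any $n$, but it still gives rise to classical moduli spaces: by Theorem \ref{coarsethm}, modules whose self-$\Ext$ groups have a given total dimension are parametrised by a quasi-separated algebraic space.

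Our second main result is Theorem \ref{picthm}. When $A$ is smooth and proper, its Morita autoequivalences are the points of a separated group scheme $\DPic(A)$, locally of finite type, with tangent space $\HH^{\odd}(A)$. In characteristic $0$, every odd Hochschild class therefore generates an algebraic flow, and this flow fixes an object if and only if the class vanishes on that object (Corollary \ref{flowcor}).

The proofs rest on a form of Artin's representability theorem with no truncation hypothesis (Theorem \ref{repthm}). Its conditions are stable under fibre products, which allows them to take the place of the usual induction on the level of truncation. Contraderived families satisfy these conditions because a finite periodic complex is just a pair of matrices, with no nilpotence condition imposed. Our parameter schemes are ordinary schemes throughout, and we do not construct derived enhancements of the stacks.

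\subsubsection*{Relation with other work}

The $\Z$-graded counterparts of our main theorems are \cite[Theorem 3.6 and Corollary 3.24]{TV}. Their proofs use bounds on Tor-amplitude, which have no periodic meaning. For derived Picard groups of finite-dimensional algebras and projective varieties, see \cite{Yek,Rou}. The relation between derived Picard groups and Hochschild cohomology is due to Keller \cite{Kel}, and Opper \cite{Opp} integrates part of Hochschild cohomology by means of an exponential.

In \cite{Sei}, Seidel proposed treating odd Hochschild classes of a Fukaya category as vector fields on a moduli space of objects, with flux measured by elliptic curves in the derived Picard group. He proved uniqueness results for the resulting families, and pointed out that existence is much harder. For smooth and proper categories, our results supply the moduli space, the group and algebraic families. For Fukaya categories and classes coming from $\rH^1$ of the manifold, actions have been constructed geometrically: algebraic actions for surfaces in \cite{AS}, and $p$-adic analytic actions under monotonicity or genericity hypotheses in \cite{Kar}.

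The ingredients of \S\ref{repsn} are Artin's algebraisation theorem \cite{Art} and the use of infinite products to prove openness of versality, an idea taken from \cite{Hal,BHL}. Lurie's representability theorem \cite[Chapter 18]{SAG} assumes that values on ordinary rings are truncated. Presentations of stacks by smooth hypergroupoids come from \cite{Pri2}; see also \cite{BG}.

\tableofcontents

\subsubsection*{Notation}

Fix an algebraically closed field $k$. Its characteristic is arbitrary until \S\ref{flowsn}. The letters $R$ and $S$ denote ordinary commutative $k$-algebras, and $\Art_k$ is the category of local Artinian $k$-algebras with residue field $k$. A \emph{nilpotent extension} is a surjection with nilpotent kernel, and a surjection in $\Art_k$ is \emph{small} if its kernel is one-dimensional.

\emph{Periodic} means $\Z/2$-graded, and the rank or dimension of a periodic module is the sum over both parities. We write $\HHom$ and $\EEnd$ for complexes of morphisms, $\map$ for mapping spaces, and $\cD^{\simeq}$ for the space of objects and equivalences of a dg category or $\infty$-category $\cD$. Fibres, limits and colimits of spaces are taken in the homotopy sense.

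\section{Background results}

\subsection{Periodic contraderived categories}

\begin{definition}
Let $\cD^{\ctr}(S)$ be the $\infty$-category associated to the dg category of all periodic complexes of projective $S$-modules. Its equivalences are the homotopy equivalences.

Call such a complex \emph{finite} if its terms are finitely generated, and write $\MF(S)$ for the dg category of finite complexes. Let $\cD^{\fin}(S)\subset \cD^{\ctr}(S)$ consist of the homotopy summands of finite complexes.
\end{definition}

This is the contraderived category in the sense of \cite{Bec}, which for Artinian $S$ is that of \cite{Pos}. It is stable, cocomplete and symmetric monoidal. Tensor products and base change preserve colimits, and objects of $\cD^{\fin}(S)$ are dualisable. The usual periodic derived category is the full subcategory of h-projective complexes.

\begin{lemma}\label{regularlemma}
If $S$ is Noetherian of finite global dimension, then $\cD^{\ctr}(S)$ is the periodic derived category of $S$, and $\MF(S)$ is equivalent to its subcategory of perfect complexes.
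\end{lemma}
\begin{proof}
The cycles of an acyclic periodic complex of projectives are syzygies of arbitrarily high order. They are therefore projective, so the complex is contractible. This proves the first statement.

Finite complexes and perfect complexes both have finitely generated cohomology. Conversely, suppose $\rH^*N$ is finitely generated. If it is projective then $N\simeq \rH^*N$. Otherwise, choose a finite free complex $P$ with zero differential and a map $P\to N$ surjective on cohomology. The cohomology of the cone has smaller projective dimension. By induction, $N$ is both perfect and equivalent to a finite complex.
\end{proof}

\begin{lemma}\label{locallemma}
Take $N\in\cD^{\fin}(S)$.
\begin{enumerate}
\item \'Etale locally on $\Spec S$, the complex $N$ is equivalent to a finite complex.
\item If $N$ is finite, then near any prime $\p$ it is the direct sum of a contractible complex and a free complex of rank $\dim \rH^*(N\ten_S\kappa(\p))$.
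\item The function $\p\mapsto \dim\rH^*(N\ten_S\kappa(\p))$ is upper semicontinuous. If it vanishes identically, then $N\simeq 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The object $N$ is the summand of a finite complex $\tilde N$ determined by a chain map $e$ with $e^2\sim e$. These data descend to a finitely generated subring, so for (1) we may assume $S$ Noetherian. Over the henselisation $S^h$ at a prime, the finite commutative algebra $S^h[e]$ is a product of local rings. The idempotent $[e]$ of its image in $\rH^{\ev}\EEnd(\tilde N\ten_S S^h)$ therefore lifts to an idempotent chain map. The image of this map is a finite complex equivalent to $N\ten_SS^h$, and these data descend to an \'etale neighbourhood.

For (2), trivialise $N$ near $\p$. A matrix entry of the differential which is invertible at $\p$ splits off a contractible summand of rank $2$. Repeat until the differential vanishes at $\p$. Part (3) follows from (1) and (2), because $\rH^{\ev}\EEnd(N)$ commutes with flat base change.
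\end{proof}

\begin{definition}
Say that $N\in\cD^{\fin}(S)$ has \emph{constant rank} $r$ if it is \'etale locally equivalent to a free complex of rank $r$ with zero differential.
\end{definition}

\begin{lemma}\label{stratalemma}
For $N\in \cD^{\fin}(S)$, there is a locally closed subscheme of $\Spec S$ through which $\Spec S'$ factors if and only if $N\ten_SS'$ has constant rank $r$. A finite complex of constant rank is locally the direct sum of a contractible complex and a complex with zero differential.
\end{lemma}
\begin{proof}
Restrict to the open set where the cohomology of the fibres has dimension at most $r$. We claim that the condition is closed there. This can be checked \'etale locally, so by Lemma \ref{locallemma} we may assume that $N$ is free of rank at most $r$.

An equivalence from $N\ten_SS'$ to a free complex of rank $r$ with zero differential is surjective on fibres, hence an isomorphism. Thus the locus is empty if $N$ has rank less than $r$, and otherwise is cut out by the entries of the differential. The same argument, applied to the free summand in Lemma \ref{locallemma}(2), proves the second statement.
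\end{proof}

\subsection{Families of modules}

A periodic dg $k$-algebra $A$ is \emph{proper} if $\rH^*A$ is finite-dimensional, and likewise for modules. It is \emph{smooth} if it is perfect over $A^e:=A\ten_kA^{\mathrm{op}}$. It is \emph{of finite type} if it is a compact object of the $\infty$-category $\Alg$ of periodic dg $k$-algebras. Equivalently, it is a homotopy retract of a cell algebra $k\langle x_1,\ldots,x_m\rangle$ with $dx_i\in k\langle x_1,\ldots,x_{i-1}\rangle$ \cite[Proposition 2.2]{TV}.

Algebras of finite type are smooth, and smooth proper algebras are of finite type \cite[Proposition 7.3.5.8]{HA}. A smooth dg category has a compact generator, so we lose nothing by working with algebras.

Since $\cD^{\ctr}(S)$ is tensored over $\cD^{\ctr}(k)$, we can form $A$-modules and bimodules in it, together with their relative tensor products. By \cite[\S 4.7.1]{HA}, the space of $A$-module structures on a given object $V$ is
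\begin{equation}\label{fibreeqn}
\map_{\Alg}(A,\EEnd_S(V)).
\end{equation}

\begin{definition}\label{modulidef}
Let $\cM_A(S)$ be the space of $A$-modules in $\cD^{\ctr}(S)$ whose underlying object is equivalent to a finite complex.
\end{definition}

Thus $\cM_k(S)\simeq \MF(S)^{\simeq}$, and the fibres of $\cM_A(S)\to\cM_k(S)$ are the spaces \eqref{fibreeqn}. For $R\in\Art_k$, the fibres of $\cM_A(R)\to\cM_A(k)$ are periodic versions of the contraderived deformation spaces of \cite{Pri}. When $S$ is smooth over $k$, Lemma \ref{regularlemma} says that $\cM_A(S)$ is the space of dg $A\ten_kS$-modules which are perfect over $S$, as in \cite{TV}.

Suppose that $A$ is smooth, and set $A^!:=\RHom_{A^e}(A,A^e)$. For $A$-modules $V,W$ in $\cD^{\ctr}(S)$, with $V$ lying over $\cD^{\fin}(S)$, put
\begin{equation}\label{homeqn}
\RHom_A(V,W):=A^!\ten_{A^e}(V^{\vee}\ten_SW)\in\cD^{\ctr}(S).
\end{equation}
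Because $A$ is perfect over $A^e$, this object represents $X\mapsto\map_A(X\ten_SV,W)$. It commutes with base change, and lies in $\cD^{\fin}(S)$ whenever $W$ does. For the same reason, tensor products over $A$ preserve the property of lying over $\cD^{\fin}(S)$.

\section{Representability without truncation}\label{repsn}

\subsection{Admissible functors}

\begin{definition}\label{admdef}
Say that a functor $F$ from commutative $k$-algebras to spaces is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] $F$ preserves filtered colimits.
\item[(A2)] For any nilpotent extension $S_0\to S_{01}$ and any morphism $S_1\to S_{01}$, the map $F(S_0\by_{S_{01}}S_1)\to F(S_0)\by_{F(S_{01})}F(S_1)$ is an equivalence.
\item[(A3)] For any tower $\ldots\to S_2\to S_1$ of nilpotent extensions, the map $F(\varprojlim S_n)\to\varprojlim F(S_n)$ is an equivalence.
\item[(A4)] For $S$ finitely generated, $x\in F(S)$ and $M$ a finitely generated $S$-module, the $S$-modules $\pi_iT_x(F,M)$ are finitely generated for all $i\ge 0$. Here $T_x(F,M)$ is the fibre of $F(S\oplus M)\to F(S)$ over $x$, pointed by the trivial lift.
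\end{enumerate}
\end{definition}

To interpret (A4), note that $T_x(F,-)$ preserves finite products by (A2). A set-valued functor on $S$-modules which preserves finite products automatically takes values in $S$-modules, and natural transformations between such functors are linear.

\begin{lemma}\label{limitlemma}
Affine $k$-schemes of finite type are admissible, and so are finite limits of admissible functors.
\end{lemma}
\begin{proof}
Only (A4) for a fibre product $F_1\by_{F_0}F_2$ needs comment. It follows from the exact sequences $\pi_{i+1}T_0\to\pi_i(T_1\by_{T_0}T_2)\to\pi_iT_1\by\pi_iT_2$.
\end{proof}

\begin{definition}
A morphism $F\to G$ is \emph{versal at} $x\in F(k)$ if the following holds for every small extension $R'\to R$ and every $y\in F(R)$ reducing to $x$: the map from the space of lifts of $y$ to $F(R')$ to the space of lifts of its image to $G(R')$ is surjective on $\pi_0$. The morphism is \emph{versal} if it is versal at every $x$.

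An \emph{atlas} for $F$ is a versal morphism $U\to F$, with $U$ a coproduct of affine schemes of finite type, such that $U(k)\to\pi_0F(k)$ is surjective.
\end{definition}

Versality and surjectivity on $k$-points are stable under composition and base change. A morphism between schemes or algebraic spaces locally of finite type over $k$ is versal if and only if it is smooth.

\subsection{Construction of atlases}

We will use Artin's algebraisation theorem \cite[Theorem 1.6]{Art} in the following form. Let $\bar F$ be a set-valued functor on $k$-algebras which preserves filtered colimits. Let $(\hat R,\m)$ be a complete local Noetherian $k$-algebra with residue field $k$, and let $\hat\xi\in\bar F(\hat R)$ be formally versal. Then there are a finitely generated $k$-algebra $S$, a closed point $s$, an isomorphism $\hat S_s\cong\hat R$ and an element $\xi\in\bar F(S)$ which agrees with $\hat\xi$ in $\bar F(\hat R/\m^n)$ for all $n$.

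\begin{lemma}\label{alglemma}
If $F$ is admissible and $x\in F(k)$, then there are a finitely generated $k$-algebra $S$ and a morphism $\xi\co\Spec S\to F$ which is versal at a closed point $s$ mapping to $x$.
\end{lemma}
\begin{proof}
For $R\in\Art_k$, let $D(R)$ be the set of components of the fibre of $F(R)\to F(k)$ over $x$. Condition (A2) gives Schlessinger's conditions (H1) and (H2), and (A4) gives (H3). Thus $D$ has a hull $\hat R$ \cite[Theorem 2.11]{Sch}. A compatible sequence of components in a tower of spaces lifts to a point of the limit, so by (A3) the formal family comes from some $\hat\xi\in F(\hat R)$.

The deformation functor of $[x]$ in $\bar F:=\pi_0F$ is the quotient of $D$ by the group $\pi_1(F(k),x)$. The quotient map is smooth, so $\hat\xi$ is formally versal for $\bar F$, and Artin's theorem provides $(S,s,\xi)$. Choose the identification of $\xi(s)$ with $x$ so that $\xi$ and $\hat\xi$ agree in $D(\hat R/\m^2)$. By smoothness of the hull, the completion of $\xi$ is induced from $\hat\xi$ by an endomorphism of $\hat R$ which is the identity modulo $\m^2$. This is an automorphism, so the completion of $\xi$ is also a hull for $D$.

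Now take a small extension $R'\to R$ and a map $f\co S\to R$ centred at $s$, and suppose that $f(\xi)$ lifts to $F(R')$. By smoothness of the hull, $f$ lifts to some $f'\co S\to R'$. Apply (A2) to the isomorphism $R'\by_RR'\cong R'\by_kk[\eps]$, with $f'$ as base point. This identifies the map from lifts of $f$ to lifts of $f(\xi)$ with
\[
T_s(\Spec S,k)\to T_x(F,k),
\]
which is surjective on $\pi_0$ by the definition of a hull.
\end{proof}

\begin{lemma}\label{openlemma}
Let $F$ be admissible and $S$ finitely generated. If $\xi\co\Spec S\to F$ is versal at a closed point $s$, then it is versal at all closed points in a neighbourhood of $s$.
\end{lemma}
\begin{proof}
For an $S$-module $M$, let $\fE(M)$ be the space of pairs consisting of a square-zero extension $S'$ of $S$ by $M$ and a lift of $\xi$ to $F(S')$. This is functorial in $M$ by pushout. By (A2), it preserves finite products and sends short exact sequences to fibre sequences. Hence $E:=\pi_0\fE$ is a half-exact $S$-linear functor. It has four further properties.

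(i) \emph{If $M$ is finitely generated, then so is $E(M)$.} This follows from (A4) and the exact sequence $\pi_0T_{\xi}(F,M)\to E(M)\to\Exal_k(S,M)$.

(ii) \emph{Every element of $E(M)$ comes from a finitely generated submodule of $M$.} As $S$ is finitely presented, any extension of $S$ by $M$ is a filtered union of extensions by such submodules, and we apply (A1).

(iii) \emph{For a countable family of modules, $E(\prod_iM_i)\to\prod_iE(M_i)$ is surjective.} Given pairs $(S'_i,\xi'_i)$, condition (A2) provides compatible lifts of $\xi$ to the rings $S'_1\by_S\ldots\by_SS'_n$. Then (A3) provides a lift to their limit.

(iv) \emph{The morphism $\xi$ is versal at a closed point $t$ if and only if $E(\kappa(t))=0$.} Given a small extension $R'\to R$ and $f\co S\to R$ centred at $t$, put $S':=S\by_RR'$. Lifts of $f$ are the same as sections of $S'\to S$. By (A2), lifts of $f(\xi)$ to $R'$ are the same as lifts $\xi'$ of $\xi$ to $S'$. So the lifting problem can be solved exactly when $(S',\xi')$ is zero in $E(\kappa(t))$. Moreover, every extension $S'$ of $S$ by $\kappa(t)$ arises in this way. Indeed, if $\m'\subset S'$ is the ideal of $t$, then by the Artin--Rees lemma we can take $R'=S'/\m'^n$ for large $n$.

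We next show that $E(M)_s=0$ for all finitely generated $M$, following \cite{OB}. By half-exactness, it suffices to treat $M=S/\p$ for primes $\p$. Suppose that $\p$ is maximal with $E(S/\p)_s\ne0$. Then $\p\subset\m_s$ by linearity, and $\p\neq\m_s$ by (iv). Choose $g\in\m_s\setminus\p$. Maximality of $\p$ gives $E(S/(\p,g))_s=0$, so $g$ acts surjectively on $E(S/\p)_s$. This contradicts (i) and Nakayama's lemma.

Finally, let $Z$ be the set of closed points at which $\xi$ is not versal. Since $S$ has countable dimension over $k$, there is a countable subset $\{t_i\}\subset Z$ such that any function vanishing on it vanishes on $Z$. By (iv), we can choose non-zero elements $e_i\in E(\kappa(t_i))$. By (iii) and (ii), they are all images of one element $e\in E(M)$ with $M$ finitely generated. There is then some $g\notin\m_s$ with $ge=0$. This forces $g(t_i)=0$ for all $i$, so the neighbourhood $\{g\neq0\}$ of $s$ does not meet $Z$.
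\end{proof}

\begin{proposition}\label{atlasprop}
Every admissible functor $F$ has an atlas. For any atlas $U\to F$, every element of $F(S)$ lifts to $U$ \'etale locally on $\Spec S$.
\end{proposition}
\begin{proof}
The first statement combines Lemmas \ref{alglemma} and \ref{openlemma}. For the second, we may assume by (A1) that $S$ is finitely generated. Then $U\by_F\Spec S$ is a coproduct of admissible functors, so has an atlas $U'$. The map $U'\to\Spec S$ is versal and surjective on closed points. It is therefore a smooth surjection, and has sections \'etale locally.
\end{proof}

\subsection{Presentations}

We use the Artin $\infty$-hypergroupoids of \cite{Pri2}, but without degeneracy maps. For a semisimplicial object $X$ and a finite semisimplicial set $K$, write $M_KX$ for the object of maps from $K$ to $X$.

\begin{definition}\label{artindef}
An \'etale hypersheaf of spaces is an \emph{Artin $\infty$-stack locally of finite type} if it is the colimit of a semisimplicial scheme $X$ with the following properties. Each $X_n$ is a disjoint union of affine schemes of finite type, and the horn maps $X_n\to M_{\Lambda^n_j}X$ are smooth surjections for all $n\geq1$ and $0\le j\le n$.
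\end{definition}

For instance, an ordinary Artin stack is the colimit of the nerve of a smooth groupoid, which satisfies the same condition on horns.

\begin{theorem}\label{repthm}
If $F$ is admissible, then its \'etale hypersheafification $F^{\sharp}$ is an Artin $\infty$-stack locally of finite type.
\end{theorem}
\begin{proof}
We construct a semisimplicial presheaf $X$ over $F$ by induction. Given $X_0,\ldots,X_{n-1}$, the relative matching object
\[
P_n:=M_{\partial\Delta^n}X\by_{F^{\partial\Delta^n}}F
\]
is a coproduct of admissible functors by Lemma \ref{limitlemma}; here $P_0=F$. Let $X_n\to P_n$ be an atlas.

Horns are contractible, so they have the same relative and absolute matching objects. The map $P_n\to M_{\Lambda^n_j}X$ is therefore a base change of $X_{n-1}\to P_{n-1}$. Hence $X_n\to M_{\Lambda^n_j}X$ is versal and surjective on $k$-points, and its sheafification is a smooth surjection of schemes.

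By Proposition \ref{atlasprop}, the maps $X_n\to P_n$ are \'etale locally surjective. Thus $X^{\sharp}\to F^{\sharp}$ is a semisimplicial hypercover, and its colimit in hypersheaves is $F^{\sharp}$ \cite[\S A.5]{SAG}.
\end{proof}

\section{Moduli of periodic modules}

\subsection{The moduli stack}

We make $\MF$ strictly functorial by describing each term of a complex as the image of an idempotent matrix.

\begin{lemma}\label{fibrationlemma}
For a nilpotent extension $S\to S/I$, the dg functor $\MF(S)\to\MF(S/I)$ is a fibration in the sense of \cite{Tab}. In other words, it is surjective on complexes of morphisms and lifts homotopy equivalences.
\end{lemma}
\begin{proof}
Surjectivity follows from projectivity. Take $V\in\MF(S)$ and a homotopy equivalence $f\co V/IV\to W$. Choose a surjection $C\to W$ from a finite contractible complex. The kernel $K$ of $V/IV\oplus C\to W$ is then finite and contractible.

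A finite contractible complex is the cone on the identity of a finitely generated projective module. Hence $C$ and $K$ lift to contractible complexes $\tilde C$ and $\tilde K$ over $S$, and these are projective objects in the abelian category of periodic complexes. The inclusion of $K$ thus lifts to a chain map $\tilde K\to V\oplus\tilde C$, which is termwise split injective because $I$ is nilpotent.

Its cokernel $\tilde W$ lifts $W$, and $V\to\tilde W$ is a homotopy equivalence lifting $f$. Idempotent matrices and isomorphisms of projective modules lift along $S\to S/I$, so we can arrange that $\tilde W$ lies strictly over $W$.
\end{proof}

\begin{proposition}\label{admprop}
If $A$ is of finite type, then $\cM_A$ is admissible.
\end{proposition}
\begin{proof}
The functor $\MF$ strictly preserves the colimits and limits in (A1)--(A3), since its objects and morphisms are finite collections of matrices. By Lemma \ref{fibrationlemma}, those limits are homotopy limits of dg categories. The functor $(-)^{\simeq}$ preserves homotopy limits and filtered colimits, so $\cM_k$ satisfies (A1)--(A3).

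It now suffices to check these three conditions on the fibres \eqref{fibreeqn} of $\cM_A\to\cM_k$. For $V\in\MF(S)$, the functor
\[
S'\mapsto\EEnd_{S'}(V\ten_SS')=\EEnd_S(V)\ten_SS'
\]
preserves filtered colimits, limits and surjections. It therefore sends the diagrams in (A2) and (A3) to homotopy limits in $\Alg$. The functor $\map_{\Alg}(A,-)$ preserves homotopy limits, and it preserves filtered colimits because $A$ is of finite type.

For (A4), take $V\in\cM_A(S)$ and put $N:=\EEnd_S(V)\ten_SM$. There is a fibre sequence, natural in $M$,
\[
\map_{A^e}(\Omega_A,N)\to T_V(\cM_A,M)\to T_V(\cM_k,M),
\]
where $\Omega_A$ is the fibre of multiplication $A\ten_kA\to A$. The first term is the space of derivations from $A$ to $N$. Its homotopy groups are finitely generated, since $\Omega_A$ is a perfect bimodule and $\rH^*N$ is finitely generated.

For $i\geq1$, the group $\pi_iT_V(\cM_k,M)$ is the cohomology of $N$ in parity $1-i$. By Lemma \ref{fibrationlemma}, each component of $T_V(\cM_k,M)$ contains a complex $(V\ten_S(S\oplus M),d+\phi)$, with $\phi$ an odd cycle of $N$. Thus $\pi_0$ is also finitely generated.
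\end{proof}

The next lemma is the first-order, periodic case of the identification of contraderived deformations in \cite{Pri}.

\begin{lemma}\label{tangentlemma}
For $A$ of finite type and $V\in\cM_A(k)$, there is a canonical isomorphism $\pi_0T_V(\cM_A,k)\cong\Ext^{\odd}_A(V,V)$.
\end{lemma}
\begin{proof}
Send a deformation $V'$ over $k[\eps]$ to the class of the triangle $V\xrightarrow{\eps}V'\to V$ of $A$-modules. The same construction works naturally over $k\oplus M$ for all vector spaces $M$, so this map is linear.

A splitting $V\to V'$ extends to a map $V\ten_kk[\eps]\to V'$ of deformations, which is an equivalence by Lemma \ref{locallemma}(3). This gives injectivity.

For surjectivity, take $V$ to be a cofibrant dg $A$-module, and represent a given class by a closed odd $A$-linear endomorphism $\phi$. The module $(V\ten_kk[\eps],d+\eps\phi)$ has that class. By the homological perturbation lemma, its underlying complex is homotopy equivalent to a finite one.
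\end{proof}

\begin{theorem}\label{mainthm}
For any periodic dg $k$-algebra $A$ of finite type, $\cM_A^{\sharp}$ is an Artin $\infty$-stack locally of finite type. Its $k$-points are the proper $A$-modules, and the first-order deformations of $V$ are classified by $\Ext^{\odd}_A(V,V)$.

For each $n$, the modules with $\dim\rH^*V\le n$ form an open substack which has an atlas of finite type.
\end{theorem}
\begin{proof}
The first paragraph follows from Theorem \ref{repthm}, Proposition \ref{admprop} and Lemma \ref{tangentlemma}, since sheafification does not change the values of a functor on strictly henselian local rings. Openness follows from Lemma \ref{locallemma}(3).

Write $A$ as a homotopy retract $A\to B\to A$ of a finite cell algebra. For a finite-dimensional periodic vector space $W$ with zero differential, dg algebra maps $B\to\EEnd_k(W)$ form an affine scheme of finite type. Restriction along $A\to B$ gives a family of $A$-modules over it. Because $B$ is cofibrant, every $A$-module with cohomology $W$ occurs in this family up to quasi-isomorphism.

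There is thus a scheme $T$ of finite type mapping onto the $k$-points of our open substack. Restrict an atlas of $\cM_A$ to that substack. By Proposition \ref{atlasprop}, a quasi-compact \'etale cover of $T$ lifts to it. The lift meets only finitely many components, and these form an atlas.
\end{proof}

\begin{example}\label{hinichex}
Take $A=k$, and let $V$ have rank one in each parity, with zero differential. A versal family at $V$ is given by the complex with differentials $(a,b)$ over $k[a,b]/(ab)$.

The subfunctor of perfect complexes, which is the literal analogue of the functor in \cite{TV}, contains both axes of this family. It does not contain the restriction of the family to
\[
k[a,b]/(a,b)^2=k[a]/(a^2)\by_kk[b]/(b^2),
\]
because setting $a=b=\eps$ gives a complex which is acyclic but not contractible, as in \cite[Example 4.3]{Hin}. That subfunctor therefore fails (A2) on $\Art_k$, so is not algebraic.
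\end{example}

\subsection{Coarse moduli spaces}

We continue to assume that $A$ is of finite type. Recall that the quotient of a scheme $U$ by a smooth equivalence relation is an algebraic space $Q$, with $U\to Q$ a smooth surjection \cite[Tag 04S6]{Stacks}. Smooth surjections have sections \'etale locally, so $Q$ is also the quotient as an \'etale sheaf.

\begin{definition}
Let $\cM_A^r(S)\subset\cM_A(S)$ consist of the modules $V$ for which $\RHom_A(V,V)$ has constant rank $r$. Let $M_A^r$ be the \'etale sheaf of sets associated to $\pi_0\cM^r_A$.
\end{definition}

By Lemma \ref{stratalemma}, the subfunctors $\cM^r_A\subset\cM_A$ are locally closed. Each proper $A$-module lies in exactly one of them.

\begin{lemma}\label{isolemma}
Take $S$ finitely generated, $V\in\cM_A^r(S)$ and $W\in\cM_A(S)$. The subsheaf $Y\subset\Spec S$ on which $V$ and $W$ are \'etale locally equivalent is an algebraic space of finite type.
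\end{lemma}
\begin{proof}
The statement is \'etale local on $\Spec S$, so we may assume that $N:=\RHom_A(V,W)$ is a finite complex. Let $Z$ be the affine $S$-scheme of finite type whose $S'$-points are the even cycles of $N\ten_SS'$. The universal cycle defines a morphism from $V$ to $W$ over $Z$. By Lemma \ref{locallemma}(3), the locus where it is an equivalence is an open subscheme $Z^{\by}$. Every equivalence over an affine base is represented by a cycle, so $Y$ is the image of $Z^{\by}\to\Spec S$ as an \'etale sheaf.

Over $Z^{\by}$ we have $N\simeq\RHom_A(V,V)$, which has constant rank. By Lemma \ref{stratalemma}, the pullback of $N$ is then locally the sum of a contractible complex and one with zero differential. Its scheme of even cycles $Z\by_SZ^{\by}$ is therefore a vector bundle over $Z^{\by}$.

It follows that the open subscheme $Z^{\by}\by_SZ^{\by}$ is a smooth equivalence relation on $Z^{\by}$. Its quotient is $Y$, which is of finite type because $Z^{\by}$ is.
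\end{proof}

\begin{theorem}\label{coarsethm}
The sheaf $M^r_A$ is a quasi-separated algebraic space locally of finite type over $k$. Its $k$-points are the quasi-isomorphism classes of proper $A$-modules $V$ with $\dim\Ext^*_A(V,V)=r$.
\end{theorem}
\begin{proof}
Pull back an atlas of $\cM_A$ to $\cM_A^r$, and cover the result by affine opens. This gives a scheme $U$, locally of finite type, which is versal over $\cM^r_A$. The map $U\to M^r_A$ is an epimorphism of sheaves. By Lemma \ref{isolemma}, the equivalence relation $Y:=U\by_{M_A^r}U$ is an algebraic space of finite type over $U\by U$.

We check that the projections $Y\to U$ are smooth. Take a small extension $R'\to R$, a point $(x,y)\in Y(R)$, and a lift $x'\in U(R')$ of $x$. Since $R$ is strictly henselian, the corresponding modules satisfy $V_x\simeq V_y$. Thus $V_{x'}$ is a lift of $V_y$. Versality of $U$ gives a lift $y'$ of $y$ with $V_{y'}\simeq V_{x'}$, so that $(x',y')\in Y(R')$.

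Hence $M^r_A=U/Y$ is an algebraic space locally of finite type. It is quasi-separated because $Y\to U\by U$ is quasi-compact.
\end{proof}

\section{Autoequivalences}

In this section, $A$ is a smooth and proper periodic dg $k$-algebra. Then $A^e$ is also smooth and proper, hence of finite type. Proper and perfect $A$-modules coincide, and $\HH^*(A)=\Ext^*_{A^e}(A,A)$ is finite-dimensional. Write $A_S:=A\ten_kS$.

\subsection{The derived Picard scheme}

\begin{definition}
Let $\cI(S)\subset\cM_{A^e}(S)$ consist of the bimodules which are invertible under $\ten_{A_S}$. Let $\DPic(A)$ be the \'etale sheaf associated to $\pi_0\cI$.
\end{definition}

When $S$ is smooth over $k$, Lemma \ref{regularlemma} identifies $\pi_0\cI(S)$ with the usual group of $S$-linear Morita autoequivalences of $A_S$. In particular, $\DPic(A)(k)$ is the derived Picard group of $A$.

\begin{lemma}\label{invertiblelemma}
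The subfunctor $\cI\subset\cM_{A^e}$ is open, and is contained in $\cM^r_{A^e}$ for $r=\dim\HH^*(A)$. Tensor product makes $\DPic(A)$ a sheaf of groups.
\end{lemma}
\begin{proof}
Take $V\in\cM_{A^e}(S)$. Let $W:=\RHom_{A^{\mathrm{op}}}(V,A_S)$ be its dual as a right module, which is again a bimodule. By \eqref{homeqn}, the functor $\RHom_{A^{\mathrm{op}}}(V,-)$ commutes with colimits and with tensoring by objects of $\cD^{\ctr}(S)$. It is therefore given by tensoring with $W$. Thus $V$ is invertible if and only if the unit and counit
\[
A_S\to V\ten_{A_S}W,\qquad W\ten_{A_S}V\to A_S
\]
are equivalences.

Since $A$ is smooth and proper, all these objects lie over $\cD^{\fin}(S)$, and their formation commutes with base change. Applying Lemma \ref{locallemma}(3) to the two cones gives openness. By Lemma \ref{locallemma}(1), products and inverses of elements of $\cI$ lie in $\cI$ \'etale locally, which gives the group structure.

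If $V$ is invertible, then tensoring with $V$ is a $\cD^{\ctr}(S)$-linear autoequivalence of the category of bimodules. Hence
\[
\RHom_{A^e}(V,V)\simeq\RHom_{A^e}(A_S,A_S)\simeq\HH^*(A)\ten_kS,
\]
which has constant rank $r$.
\end{proof}

\begin{theorem}\label{picthm}
For any smooth and proper periodic dg $k$-algebra $A$, the sheaf $\DPic(A)$ is a separated group scheme locally of finite type over $k$, with countably many components. Its tangent space at the identity is $\HH^{\odd}(A)$.

If $k$ has characteristic $0$, then the identity component is a smooth algebraic group of dimension $\dim\HH^{\odd}(A)$.
\end{theorem}
\begin{proof}
By Lemma \ref{invertiblelemma}, the sheaf $\DPic(A)$ is open in $M^r_{A^e}$. By Theorem \ref{coarsethm}, it is thus a quasi-separated group algebraic space locally of finite type over a field. Any such space is a separated scheme \cite[Lemma 4.2]{Art}. By the last part of Theorem \ref{mainthm}, it is a countable union of quasi-compact open subsets.

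Since $k[\eps]$ is strictly henselian, the tangent space is the kernel of $\pi_0\cI(k[\eps])\to\pi_0\cI(k)$. The linear map from $\pi_0T_A(\cM_{A^e},k)$ to this kernel is surjective, by the exact sequence of the fibration $\cI(k[\eps])\to\cI(k)$. It is injective because that fibration has a section. Lemma \ref{tangentlemma} now identifies the tangent space with $\Ext^{\odd}_{A^e}(A,A)$.

In characteristic $0$, smoothness follows from Cartier's theorem.
\end{proof}

For $\xi\in\HH^{\odd}(A)$ and an $A$-module $E$, write $\xi_E\in\Ext^{\odd}_A(E,E)$ for the class $\xi\ten_AE$.

\begin{proposition}\label{stabprop}
For any perfect $A$-module $E$, the stabiliser of the class of $E$ in the sheaf associated to $\pi_0\cM_A$ is a closed subgroup scheme $G_E\subset\DPic(A)$. Its tangent space is $\{\xi\in\HH^{\odd}(A):\xi_E=0\}$.
\end{proposition}
\begin{proof}
Take $S$ finitely generated and $\Phi\in\cI(S)$. After an \'etale base change, $\Phi\ten_AE$ lies in $\cM_A(S)$. The pullback of $G_E$ to $\Spec S$ is then the sheaf of Lemma \ref{isolemma}, for $V=E\ten_kS$ and $W=\Phi\ten_AE$. Hence $G_E$ is a quasi-separated group algebraic space, so a scheme, and $G_E\to\DPic(A)$ is a quasi-compact monomorphism. Such a homomorphism is a closed immersion \cite[VI$_{\mathrm B}$, 1.4.2]{SGA3}.

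Let $\Phi_{\xi}$ be the bimodule over $k[\eps]$ corresponding to $\xi$. The deformation $\Phi_{\xi}\ten_AE$ has class $\xi_E$ under Lemma \ref{tangentlemma}. Automorphisms of $E$ lift to the trivial deformation, so $\Phi_{\xi}\ten_AE\simeq E\ten_kk[\eps]$ if and only if $\xi_E=0$.
\end{proof}

\subsection{Integrating Hochschild classes}\label{flowsn}

We now assume that $k$ has characteristic $0$. The next statement involves only ordinary derived categories.

\begin{corollary}\label{flowcor}
For every $\xi\in\HH^{\odd}(A)$, there are a connected commutative algebraic group $H$ with an invariant vector field $v$, an \'etale surjection $\Spec S\to H$, and an $S$-linear Morita autoequivalence $\Phi$ of $A_S$, with the following properties.
\begin{enumerate}
\item The class of the fibre $\Phi_t$ depends only on the image of $t$ in $H(k)$, and this defines an injective homomorphism from $H(k)$ to the derived Picard group.
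\item At every closed point $t$, the first-order variation of $\Phi$ along $v$ is the class $\xi\ten_A\Phi_t$.
\item For a perfect $A$-module $E$, the algebraic family $E_t:=\Phi_t\ten_AE$ has first-order variation $\xi_{E_t}$ along $v$. Its members are all quasi-isomorphic to $E$ if and only if $\xi_E=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $H$ be the smallest closed subgroup of $\DPic(A)$ whose tangent space contains $\xi$, and let $v$ be the invariant vector field extending $\xi$. By minimality, $H$ is connected and is contained in the centraliser of $\xi$. Then $\xi$ is tangent to the centre of $H$, so $H$ is commutative by minimality again.

The inclusion $H\to\DPic(A)$ is represented by an element $\Phi\in\cI(S)$ on some affine \'etale cover. As $S$ is smooth, $\Phi$ is an ordinary Morita autoequivalence. This gives (1).

The restriction of $\Phi$ to the tangent vector $v_t$ is equivalent to $\Phi_{\xi}\ten_A\Phi_t$, because both define the same point of $\DPic(A)(k[\eps])$. Automorphisms of $\Phi_t$ come from $\HH^{\ev}(A)$, so they lift to these deformations. We may therefore choose the equivalence to reduce to the identity, which proves (2).

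Tensoring with $E$ gives the first part of (3). For the second, all $E_t$ are quasi-isomorphic to $E$ if and only if $H\subset G_E$, since $H$ is reduced. By minimality of $H$ and Proposition \ref{stabprop}, this holds if and only if $\xi_E=0$.
\end{proof}

The elliptic curves of autoequivalences envisaged in \cite{Sei} now give flux lattices in odd Hochschild cohomology.

\begin{corollary}\label{fluxcor}
Let $C$ be an elliptic curve over $k$, with a non-zero invariant vector field $v$. The classes $d\phi(v)$, for homomorphisms $\phi\co C\to\DPic(A)$, form a free abelian subgroup of $\HH^{\odd}(A)$ of rank at most $2\dim\HH^{\odd}(A)$.
\end{corollary}
\begin{proof}
Every $\phi$ factors through the largest abelian subvariety $P$ of the identity component. In characteristic $0$, the group $\Hom(C,P)$ is free of rank at most $2\dim P$, and $\phi\mapsto d\phi(v)$ is additive and injective.
\end{proof}

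\begin{examples}
If $A$ is obtained from a smooth projective variety $X$ by reducing the grading on perfect complexes modulo $2$, then $\DPic(A)$ has dimension $\sum_i\dim\HH^{2i+1}(X)$. For a quintic threefold, the $\Z$-graded derived Picard group is discrete. The periodic one has dimension $4$, with tangent space $\HH^3(X)$.

Suppose instead that the $\Z/2$-graded Fukaya category of a closed symplectic manifold is smooth and proper, with Hochschild cohomology isomorphic to quantum cohomology. Then its autoequivalences form a smooth group scheme whose dimension is the sum of all the odd Betti numbers. This holds even when the manifold is simply connected, so that its classical flux group vanishes.
\end{examples}

\end{document}
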